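\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\MT}{\mathrm{MT}}
\newcommand{\WS}{\mathrm{WS}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\vars}{\operatorname{var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Asymptotically Tight Occurrence Thresholds and an Entropy Criterion for Moser--Tardos on $k$-CNF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, asymptotically in $k$, how many occurrences per variable the Moser--Tardos algorithm with fair coins can tolerate on $k$-CNF formulas. The threshold is $(2/e+o(1))2^k/k$. Below it, the algorithm stops after $O(km)$ expected resamplings on every formula with $m$ clauses, under every adaptive selection rule. Above it, some satisfiable formulas need $2^{\Omega(m)}$ resamplings. The threshold agrees to first order with the point where satisfiability becomes NP-complete, which had previously been reached only with coins biased according to the formula. The local lemma bound $2^k/(ek)$ is a second sharp threshold. Just above it the total work is still linear, but the parallel algorithm can need $m^{1-O(\log k/k)}$ rounds instead of $O(\log m)$.

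The linear bound comes from a general convergence criterion: the local lemma may be verified for a distribution other than the one the algorithm uses, at the price of their relative entropy. For coins of any fixed bias $p$, the threshold is $2^{(h(p)+o(1))k}$, where $h$ is the Shannon entropy. For $p\ne1/2$ this is exponentially beyond Shearer's bound. A related argument shows that WalkSAT solves every $k$-CNF formula with fewer than $2^k$ clauses in polynomial expected time.
\end{abstract}

\tableofcontents

\section{Introduction}

The resampling algorithm of Moser and Tardos (MT)~\cite{MT10} tosses a coin for every variable of a formula. As long as some clause is violated, it picks such a clause and tosses the coins of its variables again. Moser and Tardos proved that this process stops quickly under the hypothesis of the Lov\'asz Local Lemma (LLL). The algorithm itself makes no use of that hypothesis, and much later work asks how far beyond it the algorithm continues to succeed.

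Bounded-occurrence satisfiability is the standard test case. Let $F$ be a $k$-CNF formula in which every clause has $k$ distinct variables, and let $\Delta(F)$ be the largest number of occurrences of a variable. With fair coins, the LLL condition
\[
 e\,2^{-k}\bigl(k(\Delta(F)-1)+1\bigr)\le1
\]
allows about $2^k/(ek)$ occurrences. Satisfiability persists further. Let $f(k)$ be the largest $s$ such that every $k$-CNF formula with $\Delta(F)\le s$ is satisfiable. Kratochv\'il, Savick\'y and Tuza~\cite{KST93} showed that, for $k\ge3$, deciding satisfiability is NP-complete at $f(k)+1$ occurrences. Gebauer, Szab\'o and Tardos~\cite{GST16} proved that
\begin{equation}\label{eq:gst}
 f(k)=\left(\frac2e+O\bigl(k^{-1/2}\bigr)\right)\frac{2^k}{k}.
\end{equation}

The lower bound in \eqref{eq:gst} is algorithmic, but it changes the coins. If every variable occurs equally often with each sign, the lopsided LLL gains the factor two with fair coins. For other formulas, the proof biases each variable towards its rarer literal. Harris~\cite{Har16} improved the lower-order term, again with biased coins. Several stronger convergence criteria are known. They include Shearer's criterion~\cite{She85,KS11}, the cluster-expansion criterion~\cite{Peg14}, and criteria that go beyond Shearer's~\cite{Har16,HLS23}. To our knowledge, none has improved the leading constant $1/e$ for fair coins on arbitrary formulas.

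Gao, He and Jiang~\cite{GHJ26} recently drew attention to this distinction and settled the case $k=3$. They showed that MT with fair coins takes linear expected time when $\Delta(F)\le2$, and can take time $2^{\Theta(\sqrt m)}$ on formulas with $m$ clauses when $\Delta(F)=3=f(3)$. They proved the same for WalkSAT, the random walk that flips one random variable of a violated clause~\cite{Pap91}. Thus for $k=3$ both algorithms fail before the problem becomes hard. For large $k$, a factor of two remained between the known guarantee for MT and the hardness threshold. This leads to three questions.

\begin{enumerate}
\item \textbf{The MT threshold on $k$-CNF.} With fair coins, does MT become slow at the LLL bound, at the hardness threshold, or somewhere between them?
\item \textbf{The meaning of the LLL bound.} If MT remains fast beyond $2^k/(ek)$ occurrences, does its behavior change there at all?
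\item \textbf{The role of the coins.} How does the range in which MT is fast depend on the distribution from which it resamples?
\end{enumerate}

\subsection{Our results}

We answer all three questions asymptotically in $k$. Unless stated otherwise, the algorithms start from a random assignment, MT uses fair coins, and the violated clause is chosen uniformly. An \emph{adaptive rule} may instead choose it according to the whole history. We write $T_{\MT}(F)$ for the number of resamplings and $T_{\WS}(F)$ for the number of WalkSAT flips.

Our main result is that the bias is unnecessary.

\begin{theorem}\label{thm:linear}
Let $k\ge3$, and let $F$ be a $k$-CNF formula with $m$ clauses and
\[
 \Delta(F)\le\frac{2^{k+1}}{ek}-\frac2k .
\]
Then $\E[T_{\MT}(F)]\le2(k+2)m$ under every adaptive rule. From any fixed initial assignment, the expected time is $O_k(m)$.
\end{theorem}

The matching lower bound is unconditional and applies to both algorithms.

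\begin{theorem}\label{thm:hard}
For every $k\ge3$ there is an infinite family of satisfiable $k$-CNF formulas $F$ with $\Delta(F)\le f(k)+1$ such that, under every adaptive rule,
\[
 \E[T_{\MT}(F)]=2^{\Omega_k(m)},\qquad \E[T_{\WS}(F)]=2^{\Omega_k(m)},
\]
where $m$ is the number of clauses of $F$.
\end{theorem}

Let $\Delta_{\MT}(k)$ be the largest $s$ such that MT has polynomial expected time on all satisfiable $k$-CNF formulas with $\Delta(F)\le s$. The two theorems and \eqref{eq:gst} give the answer to the first question.

\begin{corollary}\label{cor:threshold}
For every $k\ge3$, we have $\lfloor 2^{k+1}/(ek)-2/k\rfloor\le\Delta_{\MT}(k)\le f(k)$. Hence
\[
 \Delta_{\MT}(k)=\left(\frac2e+O\bigl(k^{-1/2}\bigr)\right)\frac{2^k}{k}.
\]
\end{corollary}

So the gap between MT and the hardness threshold found in~\cite{GHJ26} vanishes to first order as $k$ grows. Unless $\mathrm{NP}=\mathrm{RP}$, no algorithm with polynomial expected time improves on the constant $2/e$.

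The LLL bound nevertheless marks a real transition. In each round, \emph{parallel MT} resamples a maximal family of variable-disjoint violated clauses. If $\Delta(F)\le(1-\eps)2^k/(ek)$, it takes $O(\eps^{-1}\log m)$ expected rounds~\cite[Theorem~1.3]{MT10}. The constant $1/e$ in that statement is sharp.

\begin{theorem}\label{thm:depth}
For every $0<\eps\le1/2$ and all sufficiently large $k$, there is an infinite family of satisfiable $k$-CNF formulas $F$ with $\Delta(F)\le(1+\eps)2^k/(ek)$ and the following property. Under every adaptive rule, with probability at least $1/2$, one designated clause is resampled at least $m^{1-O(\log k/k)}$ times. In particular, parallel MT then takes at least that many rounds.
\end{theorem}

The worst-case expected cost therefore has three phases. In the table, the occurrence bound is $c\,2^k/(ek)$ with $c$ fixed and $k$ large, and the constants may depend on $c$ and $k$.
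\begin{center}
\begin{tabular}{lll}
\toprule
Range & Resamplings & Parallel rounds\\
\midrule
$c<1$ & $O(m)$ & $O(\log m)$\\
$1<c<2$ & $O(m)$ & $m^{1-O(\log k/k)}$\\
$c>2$ & $2^{\Omega(m)}$ & $2^{\Omega(m)}$\\
\bottomrule
\end{tabular}
\end{center}
In the middle phase, no analysis can bound the expected number of resamplings of each clause by a constant. Such bounds are what the usual witness-tree arguments provide, so Theorem~\ref{thm:linear} needs an argument that controls only the total.

That argument works in the general variable setting. We write $A\sim B$ when the bad events $A$ and $B$ are equal or can disagree on a common variable (Definition~\ref{def:conflict}). We also write $\KL(\pi\|q)=\sum_a\pi(a)\ln(\pi(a)/q(a))$.

\begin{theorem}\label{thm:criterion}
Let MT sample from a product distribution $\pi=\prod_v\pi_v$ on finite domains, with a finite family $\cA$ of bad events. Let $q=\prod_vq_v$ be any product distribution with the same support. Suppose that $\eps>0$ and positive numbers $\mu_A$ satisfy
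\[
 (1+\eps)\,q(A)\,\exp\Bigl(\sum_{v\in\vars(A)}\KL(\pi_v\|q_v)\Bigr)\prod_{B\sim A}(1+\mu_B)\le\mu_A
 \qquad(A\in\cA).
\]
Put $R_v=\max_a\ln\frac{q_v(a)}{\pi_v(a)}+\max_a\ln\frac{\pi_v(a)}{q_v(a)}$. Then, under every adaptive rule,
\[
 \E[T_{\MT}]\le\frac1{\ln(1+\eps)}\Bigl(\sum_{A\in\cA}\ln(1+\mu_A)+\sum_vR_v\Bigr).
\]
\end{theorem}

For $q=\pi$ this is a lopsided LLL condition with slack. The closest earlier result is due to Achlioptas and Iliopoulos~\cite{AI16}, who introduced the idea of analyzing a local search algorithm against a measure that it does not sample from. For a clause $A$, their criterion charges $q(A)\prod_{v\in\vars(A)}\max_a\pi_v(a)/q_v(a)$. Theorem~\ref{thm:criterion} replaces this worst-case ratio by relative entropy. For biases of order $1/k$, as in~\cite{GST16}, the worst-case ratio costs a constant factor per clause, whereas relative entropy costs $1+O(1/k)$.

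For unfair coins the gain is exponential. Let $h(p)=-p\log_2p-(1-p)\log_2(1-p)$, and let $\bar p=\max\{p,1-p\}$.

\begin{theorem}\label{thm:bias}
Fix $0<p<1$, and let MT set each variable to true with probability $p$.
\begin{enumerate}
\item If $e\,(\bar p\,k\,\Delta(F)+1)\le2^{h(p)k}$, then $\E[T_{\MT}(F)]=O_{k,p}(m)$ under every adaptive rule.
\item For every $k>16/p^2$, there is an infinite family of satisfiable $k$-CNF formulas with $\Delta(F)\le2^{h(p)k+O_p(\sqrt k)}$ and $\E[T_{\MT}(F)]=2^{\Omega_k(m)}$ under the uniform rule.
\end{enumerate}
\end{theorem}

The LLL, even in Shearer's form, guarantees only the min-entropy exponent $\log_2(1/\bar p)$; see Remark~\ref{rem:shearer}. For $p=1/4$ that exponent is $0.415\ldots$, while the true one is $h(1/4)=0.811\ldots$.

We do not determine the occurrence threshold of WalkSAT. We do determine how many \emph{clauses} it can always handle.

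\begin{theorem}\label{thm:ws}
Let $F$ be a $k$-CNF formula with $n$ variables and $1\le m<2^k$ clauses. From every initial assignment and under every adaptive rule,
\[
 \E[T_{\WS}(F)]\le\frac{k\,\bigl(n+(k+1)H_n\bigr)}{k-\log_2m},\qquad H_n=\sum_{j=1}^n\frac1j .
\]
\end{theorem}

Since $k-\log_2m\ge1/(m+1)$, this bound is polynomial in the size of $F$. The hypothesis cannot be relaxed, because $2^k$ clauses can be unsatisfiable.

\subsection{Technique overview}

\paragraph{The criterion.}
Write down in advance the sequence of values that each variable will take. MT reads each sequence in order and cannot skip an entry. However the clauses are selected, the entries it reads are therefore a fair sample. In particular, for any function $\phi_v$ with mean zero, the expected sum of $\phi_v$ over the discarded values of $v$ is only a boundary term. We may thus multiply the weight of each value $a$ by $e^{\phi_v(a)}$ before summing over possible executions, at no cost per step. This can be read as a version of Moser's entropy argument~\cite{Mos09} in which we are free to choose the code for each variable.

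For fair coins we choose $\phi_x$ to offset the imbalance between the two signs of $x$. Every literal then behaves as if it conflicted with half of the occurrences of its variable. For biased coins we also subtract $\ln\pi_x$, which gives every clause the weight $2^{-h(p)k}$.

\paragraph{The lower bounds.}
Theorem~\ref{thm:hard} combines a chain of implications from~\cite{GHJ26} with the forcing gadgets of~\cite{KST93}. For Theorem~\ref{thm:depth} we use a tree in which each variable occurs once positively and many times negatively. The number of resamplings of the root is at least the value of an explicit recursion. Its small fixed point disappears at $2^k/(ek)$ occurrences. For biased coins we forbid all typical patterns on the neighborhoods of an expander, so that resampling keeps restoring a violated pattern.

\paragraph{WalkSAT.}
We build a potential from the occupation measure of the walk itself. Reveal the variables in random order, and predict each from the earlier ones using that measure. With fewer than $2^k$ clauses, the variables of the selected clause are on average predicted better than by a fair coin. Flipping one of them then makes the assignment less typical, which cannot continue for long.

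\subsection{Organization}

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:criterion} proves the criterion, and Section~\ref{sec:linear} derives the linear bounds. Sections~\ref{sec:hard}, \ref{sec:depth} and~\ref{sec:bias} construct the three hard families. Section~\ref{sec:ws} treats WalkSAT, and Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminary}\label{sec:prelim}

\subsection{Formulas and bad events}

A $k$-CNF formula is an indexed list of $m$ clauses, each consisting of $k$ literals on distinct variables. Let $V$ be the set of variables that occur, and let $n=|V|$. We write $\Delta(x,F)$ for the number of clauses containing $x$ or $\neg x$. Thus $\sum_x\Delta(x,F)=km$ and $n\le km$.

In the general setting, each $v\in V$ has a finite domain $\Omega_v$ and a distribution $\pi_v$ with full support. A bad event $A$ has a set $\vars(A)\subseteq V$ of variables and is identified with a nonempty subset of $\prod_{v\in\vars(A)}\Omega_v$. Bad events are indexed, so two different events may describe the same set. A clause is the bad event consisting of its one violating assignment.

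\begin{definition}\label{def:conflict}
Events $A$ and $B$ \emph{conflict}, written $A\sim B$, if $A=B$ or if there are $\alpha\in A$, $\beta\in B$ and $v\in\vars(A)\cap\vars(B)$ with $\alpha_v\ne\beta_v$.
\end{definition}

If $A$ and $B$ do not conflict, then on every common variable they force the same single value. Two different clauses conflict exactly when they contain complementary literals.

\subsection{The algorithms and the resampling table}

Let $X_t$ be the assignment after $t$ steps, and let $T$ be the first time at which no bad event occurs. An adaptive rule selects an event that occurs under $X_t$. It may use the history and independent randomness, but not the outcomes of future steps.

MT draws $X_0$ from $\pi$. At each step it redraws every variable $v$ of the selected event independently from $\pi_v$. WalkSAT draws $X_0$ uniformly and flips one uniformly chosen variable of the selected clause. A round of parallel MT can be carried out one clause at a time, so parallel MT corresponds to an adaptive rule.

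Following~\cite{MT10}, we generate MT from a \emph{table} of independent entries $\omega_{v,j}\sim\pi_v$, for $v\in V$ and $j\ge0$. After $v$ has been resampled $j$ times, its value is $\omega_{v,j}$. The entries revealed at a step are independent of the history and of the selected event.

\subsection{Two auxiliary facts}

\begin{lemma}\label{lem:drift}
Let $Z_t$ be a bounded adapted process with $Z_T=0$ whenever $T<\infty$. Suppose that, before time $T$, its conditional expected decrease per step is at most $c>0$. Then $\E[T]\ge\E[Z_0]/c$.
\end{lemma}

\begin{proof}
We may assume $\E[T]<\infty$. Summing over steps gives $\E[Z_0]-\E[Z_{\min(T,t)}]\le c\,\E[T]$. Let $t\to\infty$ and apply dominated convergence.
\end{proof}

\begin{theorem}[Marcus, Spielman and Srivastava~\cite{MSS15}]\label{thm:mss}
For every $k\ge3$ and infinitely many $n$, there is a simple $k$-regular bipartite graph with $n$ vertices on each side whose biadjacency matrix $B$ satisfies $\|Bz\|_2\le2\sqrt{k-1}\,\|z\|_2$ for all $z\perp\one$.
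\end{theorem}

\section{An Entropy Criterion for Moser--Tardos}\label{sec:criterion}

This section proves Theorem~\ref{thm:criterion} in the following form, which is easier to apply.

\begin{theorem}\label{thm:tilt}
For each $v$, let $\phi_v:\Omega_v\to\mathbb R$ have mean zero under $\pi_v$. Define
\[
 \Phi(\sigma)=\sum_{v\in V}\phi_v(\sigma_v),\qquad
 w_A=\sum_{\alpha\in A}\ \prod_{v\in\vars(A)}\pi_v(\alpha_v)\,e^{\phi_v(\alpha_v)} .
\]
Suppose that $\eps>0$ and positive numbers $\mu_A$ satisfy
\begin{equation}\label{eq:tilt}
 (1+\eps)\,w_A\prod_{B\sim A}(1+\mu_B)\le\mu_A\qquad(A\in\cA).
\end{equation}
Then, under every adaptive rule,
\begin{equation}\label{eq:tilt-bound}
 \E[T_{\MT}]\le\frac1{\ln(1+\eps)}\Bigl(\sum_{A\in\cA}\ln(1+\mu_A)+\sum_{v\in V}\max\phi_v\Bigr).
\end{equation}
From a fixed initial assignment $\sigma$, the same bound holds with $\ln(1/\pi(\sigma))-\Phi(\sigma)$ added inside the parentheses.
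\end{theorem}

\subsection{Layered words}

The two lemmas below are standard. They use the Cartier--Foata normal form~\cite{CF69}, as in the stable set sequences of Kolipaka and Szegedy~\cite{KS11} and the swapping arguments of Kolmogorov~\cite{Kol18}. We include the proofs because we need to track which table entries are read.

A \emph{word} is a finite sequence $G=(A_1,\ldots,A_t)$ of bad events, and $|G|=t$ is its length. Let $N_v(G)$ be the number of positions $i$ with $v\in\vars(A_i)$. For each $v\in\vars(A_i)$, position $i$ \emph{reads} the entry $\omega_{v,j}$ with $j=N_v(A_1,\ldots,A_{i-1})$. The word is \emph{consistent} with the table if, for every $i$, the entries read at position $i$ form an element of $A_i$. The list of the first $t$ events resampled by MT is always consistent.

Fix a linear order on $\cA$. A word is \emph{layered} if it is a concatenation of nonempty layers $I_1,\ldots,I_\ell$, where $\ell\ge0$, such that
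\begin{itemize}
\item each layer lists pairwise non-conflicting events in the fixed order, and
\item every event of $I_{j+1}$ conflicts with some event of $I_j$.
\end{itemize}

\begin{lemma}\label{lem:sort}
Every consistent word has a permutation that is layered and consistent.
\end{lemma}

\begin{proof}
Define the height of a position to be one more than the largest height of an earlier position whose event conflicts with it. The height is $1$ if there is no such position. Sort the positions by height, breaking ties by the fixed order. Positions of equal height do not conflict, and a position of height $j+1$ conflicts with one of height $j$. So the sorted word is layered.

Sorting preserves the order of every conflicting pair. It can therefore be carried out by swapping adjacent non-conflicting events. Two such events force the same value on each common variable. In a consistent word, the two entries they read from that variable are thus equal. The swap does not change the values read by any event, so it preserves consistency.
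\end{proof}

\begin{lemma}\label{lem:sum}
Suppose that $\lambda_A\ge0$ and $\lambda_A\prod_{B\sim A}(1+\mu_B)\le\mu_A$ for all $A$. Then
\[
 \sum_{G=(A_1,\ldots,A_t)\textnormal{ layered}}\ \prod_{i=1}^t\lambda_{A_i}\le\prod_{A\in\cA}(1+\mu_A).
\]
\end{lemma}

\begin{proof}
For $J\subseteq\cA$, let $W_\ell(J)$ be the total weight of layered words with at most $\ell$ layers whose first layer, if there is one, lies in $J$. We show by induction that $W_\ell(J)\le\prod_{A\in J}(1+\mu_A)$. We have $W_0(J)=1$. Let $\Gamma(I)$ be the set of events that conflict with a member of $I$. Splitting off the first layer gives
\[
 W_{\ell+1}(J)\le\sum_{I\subseteq J}W_\ell(\Gamma(I))\prod_{A\in I}\lambda_A
 \le\sum_{I\subseteq J}\prod_{A\in I}\Bigl(\lambda_A\prod_{B\sim A}(1+\mu_B)\Bigr)
 \le\prod_{A\in J}(1+\mu_A).
\]
Take $J=\cA$ and let $\ell\to\infty$.
\end{proof}

\subsection{The tilted sum over executions}

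\begin{proof}[Proof of Theorem~\ref{thm:tilt}]
For a word $G=(A_1,\ldots,A_t)$, define
\[
 Y_G=\one\{G\text{ is consistent}\}\,\exp\Bigl(\sum_{v\in V}\ \sum_{j=0}^{N_v(G)-1}\phi_v(\omega_{v,j})\Bigr).
\]
Different positions read disjoint sets of entries. Together they read exactly the entries in the exponent. By independence, $\E[Y_G]=\prod_iw_{A_i}$. Put
\[
 Z=\sum_{G\text{ layered}}(1+\eps)^{|G|}\,Y_G,\qquad M=\prod_{A\in\cA}(1+\mu_A).
\]
The empty word gives $Z\ge1$. Lemma~\ref{lem:sum} and \eqref{eq:tilt} give $\E[Z]\le M$.

Fix $t\ge1$ and let $\tau=\min(T,t)$. Let $G$ be the list of the first $\tau$ resampled events, and write $N_v=N_v(G)$. By Lemma~\ref{lem:sort}, some permutation of $G$ is layered and consistent. It has the same length and the same counts $N_v$. Keeping only its term in $Z$, we obtain
\[
 \ln Z\ge\tau\ln(1+\eps)+\sum_v\sum_{j=0}^{N_v-1}\phi_v(\omega_{v,j}).
\]
Since $X_0(v)=\omega_{v,0}$ and $X_\tau(v)=\omega_{v,N_v}$, this can be rewritten as
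\begin{equation}\label{eq:key}
 \tau\ln(1+\eps)\le\ln Z+\Phi(X_\tau)-\Phi(X_0)-Q,
 \qquad Q=\sum_v\sum_{j=1}^{N_v}\phi_v(\omega_{v,j}).
\end{equation}

The sum $Q$ runs over the values drawn at the first $\tau$ steps. If $A_i$ is the event selected at step $i$, then
\[
 Q=\sum_{i=1}^{t}\one\{i\le T\}\sum_{v\in\vars(A_i)}\phi_v(X_i(v)).
\]
Given the history before step $i$ and the event $A_i$, each new value $X_i(v)$ has distribution $\pi_v$. Every term therefore has mean zero, so $\E[Q]=0$. Also $\E[\Phi(X_0)]=0$, and Jensen's inequality gives $\E[\ln Z]\le\ln M$. Taking expectations in \eqref{eq:key} yields
\[
 \E[\tau]\ln(1+\eps)\le\ln M+\sum_v\max\phi_v .
\]
Letting $t\to\infty$ proves \eqref{eq:tilt-bound}.

For a fixed start $\sigma$, condition on $X_0=\sigma$. Then $\E[Z\mid X_0=\sigma]\le M/\pi(\sigma)$, and $Q$ still has mean zero. The second assertion follows from \eqref{eq:key} in the same way.
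\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $\phi_v(a)=\ln(q_v(a)/\pi_v(a))+\KL(\pi_v\|q_v)$. This function has mean zero under $\pi_v$, and $\max\phi_v\le R_v$. Moreover,
\[
 w_A=q(A)\exp\Bigl(\sum_{v\in\vars(A)}\KL(\pi_v\|q_v)\Bigr).
\]
Apply Theorem~\ref{thm:tilt}.
\end{proof}

\section{Linear Time up to the Satisfiability Threshold}\label{sec:linear}

We now prove Theorem~\ref{thm:linear} and the first part of Theorem~\ref{thm:bias}. Both follow from one calculation.

\begin{proposition}\label{prop:linear}
Let MT set each variable to true with probability $p\in(0,1)$. Put
\[
 D=\bar p\,k\,\Delta(F),\qquad c_p=\ln\frac1{1-\bar p}-h(p)\ln2 .
\]
If $e(D+1)\le2^{h(p)k}$, then under every adaptive rule
\[
 \E[T_{\MT}(F)]\le2(D+1)\left(\frac{(1+\bar p\,k)\,m}{D}+c_p\,n\right).
\]
From any fixed initial assignment, the expected time is $O_{k,p}(m)$.
\end{proposition}

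\begin{proof}
For $b\in\{0,1\}$, let $d_x(b)$ be the number of clauses whose literal on $x$ is true when $x=b$. Its mean satisfies
\[
 \bar d_x:=p\,d_x(1)+(1-p)\,d_x(0)\le\bar p\,\Delta(x,F).
\]
Set $\mu_C=\mu=1/D$ for every clause, and define
\[
 \phi_x(b)=\bigl(-\ln\pi_x(b)-h(p)\ln2\bigr)+\bigl(\bar d_x-d_x(b)\bigr)\ln(1+\mu).
\]
Both summands have mean zero under $\pi_x$.

Let $C$ be a clause, with violating values $(b_x)_{x\in\vars(C)}$. Then
\[
 w_C=2^{-h(p)k}\,(1+\mu)^{\sum_{x\in\vars(C)}(\bar d_x-d_x(b_x))}.
\]
Any other clause that conflicts with $C$ has a literal that is true under some $x=b_x$. So $C$ conflicts with at most $1+\sum_{x\in\vars(C)}d_x(b_x)$ clauses, itself included. The terms $d_x(b_x)$ cancel:
\[
 w_C\prod_{B\sim C}(1+\mu)\le2^{-h(p)k}(1+\mu)^{1+D}
 =\mu\cdot2^{-h(p)k}(D+1)\Bigl(1+\frac1D\Bigr)^{D}
 \le\frac\mu e\Bigl(1+\frac1D\Bigr)^{D}.
\]
Hence \eqref{eq:tilt} holds with $1+\eps=e\,(1+1/D)^{-D}$.

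The trapezoid rule for the convex function $1/(1+z)$ gives $\ln(1+u)\le\frac u2(1+\frac1{1+u})$ for $u\ge0$. With $u=1/D$, this shows that
\[
 \ln(1+\eps)=1-D\ln\Bigl(1+\frac1D\Bigr)\ge\frac1{2(D+1)} .
\]
Finally, $\sum_C\ln(1+\mu)\le m/D$ and $\max\phi_x\le c_p+\bar p\,\Delta(x,F)/D$. Substitute these estimates and $\sum_x\Delta(x,F)=km$ into \eqref{eq:tilt-bound}.

For a fixed start, the additional term in Theorem~\ref{thm:tilt} is $O_{k,p}(n)$. Since $n\le km$ and $D\le2^k$, the expected time is $O_{k,p}(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $p=1/2$. Then $h(p)=1$, $c_p=0$ and $D=k\Delta(F)/2\ge1$. The hypothesis on $\Delta(F)$ is equivalent to $e(D+1)\le2^k$. Proposition~\ref{prop:linear} gives
\[
 \E[T_{\MT}(F)]\le\frac{D+1}{D}\,(k+2)\,m\le2(k+2)\,m,
\]
as well as the statement about fixed initial assignments.
\end{proof}

\section{A Hard Family above the Satisfiability Threshold}\label{sec:hard}

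This section proves Theorem~\ref{thm:hard}. The implication chain and its weights are taken from the tails in~\cite[Section~4]{GHJ26}. The padding gadget is that of~\cite{KST93}.

\subsection{Construction}

By the definition of $f(k)$, there is an unsatisfiable $k$-CNF formula with at most $f(k)+1$ occurrences per variable. Delete clauses until it is minimally unsatisfiable, and call the result $U$. Choose a clause $C$ of $U$ and replace one of its literals by $\neg z$, where $z$ is a new variable. Call this formula $U_z$.

The formula $U\setminus\{C\}$ is satisfiable, and all its solutions violate $C$. So $U_z$ is satisfiable, and every solution of $U_z$ has $z=0$.

For $L\ge3$, start from the $L$ clauses
\[
 (x_1),\qquad(x_2),\qquad(\neg x_i\vee\neg x_{i+1}\vee x_{i+2})\quad(1\le i\le L-2).
\]
Their only solution sets every $x_i$ to $1$. Pad each clause to length $k$ with positive literals on new variables. For every padding variable $z$, add a copy of $U_z$ whose other variables are new. Call the resulting formula $F_L$.

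The formula $F_L$ is satisfiable, and every solution has $x_1=\cdots=x_L=1$. Each $x_i$ occurs at most three times and each padding variable occurs twice. Since $f(k)\ge k$~\cite{Tov84}, we get $\Delta(F_L)\le f(k)+1$. The number of clauses is $m=\Theta_k(L)$.

\subsection{The expected time of both algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $\theta=3/2$ and
\[
 Z_t=\sum_{i=1}^L\theta^{\,i}\bigl(1-X_t(x_i)\bigr).
\]
This vanishes at every solution, and $\E[Z_0]\ge\theta^L/2$. An update changes each variable of the selected clause with the same probability, namely $1/2$ for MT and $1/k$ for WalkSAT.

If the padded clause $(\neg x_i\vee\neg x_{i+1}\vee x_{i+2}\vee\cdots)$ is violated, then $x_i=x_{i+1}=1$ and $x_{i+2}=0$. The expected change of $Z_t$ is a positive multiple of $\theta^i+\theta^{i+1}-\theta^{i+2}=\theta^i/4$, so it is positive. Updating one of the two padded unit clauses lowers $Z_t$ by at most $\theta^2$. Updating a gadget clause leaves $Z_t$ unchanged.

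By Lemma~\ref{lem:drift}, both algorithms have expected time at least $\theta^{L-2}/2=2^{\Omega_k(m)}$ under every adaptive rule.
\end{proof}

\section{A $k$-CNF Family with Linear Work and Polynomial Parallel Time}\label{sec:depth}

This section proves Theorem~\ref{thm:depth}. Fix $0<\eps\le1/2$, let $k$ be large in terms of $\eps$, and put
\[
 d=\left\lfloor(1+\eps)\frac{2^k}{ek}\right\rfloor-1,\qquad b=(k-1)d .
\]

\subsection{Construction}

A gadget of depth $0$ at a variable $y$ has no clauses. A gadget of depth $j+1$ at $y$ consists of the $d$ clauses
\[
 (\neg y\vee y_{i,1}\vee\cdots\vee y_{i,k-1}),\qquad 1\le i\le d,
\]
on new variables $y_{i,\ell}$, together with a gadget of depth $j$ at each new variable. We call these $d$ clauses the \emph{children} of $y$. The formula $F_L$ consists of a root clause $R=(y_1\vee\cdots\vee y_k)$ and a gadget of depth $L$ at each $y_i$.

Every variable occurs once positively and at most $d$ times negatively. The all-true assignment is a solution. The number of clauses is
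\[
 m=1+kd\,\frac{b^L-1}{b-1}\le2b^L .
\]
Theorem~\ref{thm:linear} applies to $F_L$, so MT terminates almost surely and its expected total work is linear.

\subsection{A recursion that every execution must follow}

Define the following functions of the table, starting from the leaves.
\begin{itemize}
\item For a variable $y$, let $S_y$ be the sum of $K_C$ over the children $C$ of $y$. At depth $0$ this sum is $0$.
\item Let $Z_y$ be the number of zeros that precede the $(S_y+1)$-th one in $\omega_{y,0},\omega_{y,1},\ldots$.
\item For a clause $C$, let $K_C$ be the minimum of $Z_y$ over the variables $y$ that occur positively in $C$.
\end{itemize}
These quantities are finite almost surely.

\begin{lemma}\label{lem:recursion}
Every terminating execution resamples $R$ at least $K_R$ times.
\end{lemma}

\begin{proof}
Let $r_C$ be the number of resamplings of $C$. Call $C$ \emph{deficient} if $r_C<K_C$ and its negative literal, if it has one, is false in the final assignment. It suffices to show that no clause is deficient. Otherwise, let $C$ be a deficient clause farthest from the root.

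Since $C$ is satisfied at the end, some variable $y$ that occurs positively in $C$ has final value $1$. Only $C$ can resample $y$ when $y=0$, and only the children of $y$ can resample it when $y=1$. So the final entry of $y$ is a one, preceded by exactly $r_C$ zeros and $\sum_{C'}r_{C'}$ ones. Here $C'$ ranges over the children of $y$.

The $(S_y+1)$-th one, and every later one, is preceded by at least $Z_y\ge K_C>r_C$ zeros. Hence
\[
 \sum_{C'}r_{C'}<S_y=\sum_{C'}K_{C'} .
\]
Some child $C'$ therefore has $r_{C'}<K_{C'}$. Its literal $\neg y$ is false at the end, so it is deficient. This contradicts the choice of $C$.
\end{proof}

\subsection{Growth of the recursion}

Let $Z_j$ have the distribution of $Z_y$ when the gadget at $y$ has depth $j$. Let $K_j$ be the minimum of $k-1$ independent copies of $Z_j$. Different gadgets at the same level use disjoint variables. So for a gadget of depth $j+1$, the sum $S_y$ consists of $d$ independent copies of $K_j$ and is independent of the entries of $y$.

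\begin{lemma}\label{lem:bottleneck}
There is an integer $j_0=j_0(k,\eps)$ such that $\Prob(K_{j_0}\ge1)\ge1/2$.
\end{lemma}

\begin{proof}
Put $a_j=\Prob(K_j\ge1)$ and $u_j=da_j/2$. We have $Z_y=0$ exactly when the first $S_y+1$ entries of $y$ are ones. Therefore
\[
 \Prob(Z_{j+1}=0)=\tfrac12\bigl(\E[2^{-K_j}]\bigr)^d\le\tfrac12(1-a_j/2)^d\le\tfrac12e^{-u_j}.
\]
Since $a_{j+1}=\Prob(Z_{j+1}\ge1)^{k-1}$, it follows that
\[
 u_{j+1}\ge\psi(u_j),\qquad\psi(u):=d\,2^{-k}\,(2-e^{-u})^{k-1}.
\]
We claim that $\psi(u)>u$ on $[0,d/4]$. By compactness, the claim implies that $u_j>d/4$ for some $j$, which proves the lemma.

Let $\kappa=eb\,2^{-k}$ and $\delta=\eps/4$. For large $k$ we have $\kappa\ge1+\eps/2$, and so $\kappa(1-\delta)>1$. Note that
\[
 \psi(u)=\frac{\kappa}{e(k-1)}\,(2-e^{-u})^{k-1},
\]
which is positive and increasing. There are three ranges.

\emph{Range $0<u\le\delta$.} The function $\ln(2-e^{-u})$ has value $0$ and derivative $1$ at the origin. Its second derivative is at least $-2$ for $u\ge0$. Hence $\ln(2-e^{-u})\ge u-u^2\ge(1-\delta)u$. The inequality $e^z\ge ez$ now gives $\psi(u)\ge\kappa(1-\delta)u>u$.

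\emph{Range $\delta\le u\le k$.} Here $\psi(u)\ge(2-e^{-\delta})^{k-1}/(ek)>k$ for large $k$.

\emph{Range $k\le u\le d/4$.} Here $\psi(u)\ge\frac d2(1-ke^{-k})>d/4$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $d'=\lfloor d/8\rfloor$, and let $r\ge1$ be an integer. If $\Prob(K_j\ge r)\ge1/2$, then $\Prob(Z_{j+1}<d'r)\le1/(2k)$.
\end{lemma}

\begin{proof}
Consider a variable $y$ with a gadget of depth $j+1$. By Hoeffding's inequality, except with probability $e^{-d/8}$, at least $d/4$ children have $K_C\ge r$. In that case $S_y\ge2d'r$.

By the same inequality, except with probability $e^{-d'/6}$, the first $3d'r$ entries of $y$ contain at least $d'r$ zeros. The $(d'r)$-th zero is then preceded by at most $2d'r$ ones.

If both events hold, then $Z_y\ge d'r$. For large $k$, we have $e^{-d/8}+e^{-d'/6}\le1/(2k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Lemmas~\ref{lem:bottleneck} and~\ref{lem:growth}, with a union bound, show by induction that $\Prob(K_j\ge(d')^{\,j-j_0})\ge1/2$ for all $j\ge j_0$. The quantity $K_R$ is the minimum of $k$ copies of $Z_L$. So for $L>j_0$, Lemma~\ref{lem:growth} also gives
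\[
 \Prob\bigl(K_R\ge(d')^{\,L-j_0}\bigr)\ge\tfrac12 .
\]
For large $k$ we have $b\le16kd'$ and $\ln d'\ge k/2$. Hence $\ln d'/\ln b\ge1-2\ln(16k)/k$. Since $m\le2b^L$, all sufficiently large $L$ satisfy
\[
 (d')^{\,L-j_0}\ge m^{1-3\ln(16k)/k}.
\]
Lemma~\ref{lem:recursion} gives the bound on the resamplings of $R$. Parallel MT resamples $R$ at most once per round.
\end{proof}

\begin{remark}\label{rem:shearer}
The conflict graph of $F_L$ contains a complete $b$-ary tree of depth $L-1$. On sufficiently deep such trees, Shearer's criterion fails if all events have probability greater than $b^b/(b+1)^{b+1}$~\cite{She85}. That value is less than $1/(eb)$, which is less than $2^{-k}$ here. So Theorem~\ref{thm:linear} lies beyond Shearer's criterion for the lopsidependency graph.

For coins of bias $p<1/2$, the clauses other than $R$ are violated with probability $p(1-p)^{k-1}$. The same construction then defeats Shearer's criterion with $d=O_p((1-p)^{-k}/k)$. This is exponentially below the bound in Theorem~\ref{thm:bias}.
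\end{remark}

\section{A Hard Family for Biased Coins}\label{sec:bias}

This section proves the second part of Theorem~\ref{thm:bias}.

\subsection{Constructing formulas from expander graphs}

Take a graph from Theorem~\ref{thm:mss} with $n\ge k^2$. Its vertices on one side are the variables. Each vertex $u$ on the other side defines a \emph{block}, consisting of its $k$ neighbors. Consider the assignments of a block whose number $j$ of ones satisfies $|j-pk|\le4\sqrt k$. For every block and every such assignment, include the clause that forbids it. Call the resulting formula $F$.

Since $pk>4\sqrt k$, the all-false assignment is a solution. Under independent coins of bias $p$, each forbidden assignment of a block has probability
\[
 p^j(1-p)^{k-j}=2^{-h(p)k}\Bigl(\frac p{1-p}\Bigr)^{j-pk}\ge2^{-h(p)k-O_p(\sqrt k)} .
\]
These probabilities sum to at most $1$, and each variable lies in $k$ blocks. Hence $\Delta(F)\le2^{h(p)k+O_p(\sqrt k)}$. Also $m\le2^kn$.

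For an assignment $\sigma$, let $s_u$ be the number of ones in block $u$, and put
\[
 W=\sum_x\sigma(x)-pn,\qquad r=\frac n{\sqrt k}.
\]
Call $u$ \emph{active} if $|s_u-pk|\le4\sqrt k$. An active block has exactly one violated clause, and an inactive block has none. So the uniform rule resamples a uniformly random active block.

\subsection{An exponential barrier}

\begin{lemma}\label{lem:restoring}
If $|W|\le2r$, then some block is active. If $r\le|W|\le2r$, then one step changes $|W|$ by at most $k$, and its expected change is at most $-\sqrt k/3$.
\end{lemma}

\begin{proof}
The average of the numbers $s_u$ is $\bar s=pk+kW/n$. Let $a$ be the fraction of ones in $\sigma$. Theorem~\ref{thm:mss}, applied to $z=\sigma-a\one$, gives
\[
 \sum_u(s_u-\bar s)^2\le4k\,n\,a(1-a)\le kn .
\]
If $|W|\le2r$, then $|\bar s-pk|\le2\sqrt k$. Every inactive block then has $|s_u-\bar s|>2\sqrt k$. It follows that at most $n/4$ blocks are inactive, and that the sum of $|s_u-\bar s|$ over them is at most $n\sqrt k/2$.

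The deviations $s_u-\bar s$ sum to zero over all blocks. So the average of $s_u$ over active blocks is within $\frac23\sqrt k$ of $\bar s$. A resampled block has $pk$ ones in expectation. The expected change of $W$ is therefore within $\frac23\sqrt k$ of $-kW/n$.

If also $|W|\ge r$, then $k|W|/n\ge\sqrt k$. One step changes $W$ by at most $k\le r$, so it cannot reverse the sign of $W$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}, part 2]
Let $\tau$ be the first time at which $|W_t|>2r$. By Lemma~\ref{lem:restoring}, $T\ge\tau$. Put $\beta=\frac23k^{-3/2}$ and $Z_t=\exp(\beta|W_{\min(t,\tau)}|)$.

When $r\le|W_t|\le2r$, Hoeffding's lemma bounds the conditional expectation of $Z_{t+1}/Z_t$ by
\[
 \exp\bigl(-\beta\sqrt k/3+\beta^2k^2/2\bigr)=1 .
\]
When $|W_t|<r$ and $t<\tau$, we have $Z_{t+1}\le e^{\beta(r+k)}$. Thus, from any start with $|W_0|\le r$,
\[
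 e^{2\beta r}\,\Prob(\tau\le t)\le\E[Z_t]\le(t+1)\,e^{\beta(r+k)} .
\]
So $\tau\ge\lfloor\frac12e^{\beta(r-k)}\rfloor$ with probability at least $1/2$. By Chebyshev's inequality, $|W_0|\le r$ with probability at least $1/2$. Hence $\E[T_{\MT}(F)]=\exp(\Omega(n/k^2))=2^{\Omega_k(m)}$ as $n\to\infty$.
\end{proof}

\section{WalkSAT with Fewer than $2^k$ Clauses}\label{sec:ws}

This section proves Theorem~\ref{thm:ws}. We write $\sigma^x$ for $\sigma$ with $x$ flipped.

\subsection{A potential built from the occupation measure}

Fix $t\ge1$, and let $\tau=\min(T,t)$ and $N=\E[\tau]$. We may assume $N>0$. Let $C_j$ be the clause selected at $X_j$, and define the probability distribution
\[
 \eta(\sigma,C)=\frac1N\sum_{j=0}^{t-1}\Prob(j<T,\ X_j=\sigma,\ C_j=C).
\]
It is supported on pairs in which $\sigma$ violates $C$. Put $\rho=\sqrt{m/2^k}$, so that $1-\rho\ge(1-\rho^2)/2\ge2^{-k-1}$. Define
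\[
 \nu(\sigma)=\rho\sum_C\eta(\sigma,C)+(1-\rho)2^{-n}.
\]
For $S\subseteq V$, let $\nu_S(\sigma)$ be the probability that a sample from $\nu$ agrees with $\sigma$ on $S$. Our potential is
\[
 g(\sigma)=\sum_{\varnothing\ne S\subseteq V}c_S\ln\nu_S(\sigma),\qquad c_S=\frac{(|S|-1)!\,(n-|S|)!}{n!}.
\]
This is the Hart--Mas-Colell potential~\cite{HM89} of the cooperative game $S\mapsto\ln\nu_S(\sigma)$.

The coefficients of the sets of size $j$ sum to $1/j$, and $2^{-k-1-|S|}\le\nu_S(\sigma)\le1$. Hence
\begin{equation}\label{eq:range}
 -\bigl(n+(k+1)H_n\bigr)\ln2\le g(\sigma)\le0 .
\end{equation}

Let $\prec$ be a uniformly random linear order on $V$. For $x\in V$, take $S=\{y:y\preceq x\}$ and put
\[
 p_x=p_x(\sigma,\prec)=\frac{\nu_S(\sigma)}{\nu_{S\setminus\{x\}}(\sigma)}\in(0,1).
\]
Thus $p_x$ is the conditional probability of the value $\sigma(x)$ given the values of the earlier variables.

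\begin{lemma}\label{lem:ws}
For every $\sigma$ and $x$,
\begin{equation}\label{eq:gradient}
 g(\sigma^x)-g(\sigma)\le2\,\E_\prec\Bigl[\ln\frac1{2p_x}\Bigr].
\end{equation}
For every order $\prec$,
\begin{equation}\label{eq:chain}
 \sum_{\sigma,C}\eta(\sigma,C)\prod_{x\in\vars(C)}\frac1{2p_x}\le\rho .
\end{equation}
\end{lemma}

\begin{proof}
For each $S\ni x$, the probability that $\{y:y\preceq x\}=S$ is $c_S$. For this $S$ we have $\nu_S(\sigma^x)/\nu_S(\sigma)=(1-p_x)/p_x$. The sets that omit $x$ do not contribute to the difference. So
\[
 g(\sigma^x)-g(\sigma)=\E_\prec\Bigl[\ln\frac{1-p_x}{p_x}\Bigr],
\]
and \eqref{eq:gradient} follows from $4p_x(1-p_x)\le1$.

For \eqref{eq:chain}, fix $C$ and use $\nu(\sigma)=\prod_{y\in V}p_y$. Then
\[
 \sum_{\sigma\text{ violates }C}\nu(\sigma)\prod_{x\in\vars(C)}\frac1{p_x}
 =\sum_{\sigma\text{ violates }C}\ \prod_{y\notin\vars(C)}p_y=1 .
\]
Indeed, the middle expression is the total mass of a process that assigns the variables in the order $\prec$. It gives each variable of $C$ its violating value and draws every other variable from its conditional distribution under $\nu$. Since $\eta(\sigma,C)\le\nu(\sigma)/\rho$, summing over $C$ bounds the left side of \eqref{eq:chain} by $m2^{-k}/\rho=\rho$.
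\end{proof}

\subsection{The expected time of WalkSAT}

\begin{proof}[Proof of Theorem~\ref{thm:ws}]
The function $g$ depends on the law of the walk but not on its outcome. Summing the expected increments and applying \eqref{eq:gradient}, we get
\begin{align*}
 \E[g(X_\tau)-g(X_0)]
 &=N\sum_{\sigma,C}\eta(\sigma,C)\,\frac1k\sum_{x\in\vars(C)}\bigl(g(\sigma^x)-g(\sigma)\bigr)\\
 &\le\frac{2N}k\,\E_\prec\Bigl[\sum_{\sigma,C}\eta(\sigma,C)\ln\prod_{x\in\vars(C)}\frac1{2p_x}\Bigr].
\end{align*}
By Jensen's inequality and \eqref{eq:chain}, the last expression is at most
\[
 \frac{2N}k\ln\rho=-\frac Nk\,(k-\log_2m)\ln2 .
\]
Comparing this with \eqref{eq:range} gives $N\le k(n+(k+1)H_n)/(k-\log_2m)$. This bound does not depend on $t$, so we may let $t\to\infty$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

With fair coins, MT has two sharp occurrence thresholds on $k$-CNF. Its worst-case parallel time jumps from logarithmic to polynomial at $(1+o(1))2^k/(ek)$. Its worst-case total work jumps from linear to exponential at twice that value, where satisfiability also becomes NP-complete. With coins of any fixed bias, the exponent of the second threshold is their Shannon entropy.

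Two questions remain open here. First, Corollary~\ref{cor:threshold} is asymptotic and does not give the exact threshold for any fixed $k$. In particular, we do not know whether the strict inequality $\Delta_{\MT}(3)<f(3)$ of~\cite{GHJ26} persists for all $k$.

Second, we have not determined the occurrence threshold of WalkSAT. Theorem~\ref{thm:hard} shows that it is at most $f(k)$. Since $m\le n\Delta(F)/k$, Theorem~\ref{thm:ws} allows $2^{(1-o(1))k}$ occurrences when $n\le2^{o(k)}$. We conjecture that the same exponent is correct for all $n$. A proof would require a local version of the counting step \eqref{eq:chain}.

\section*{AI methodology}
\addcontentsline{toc}{section}{AI methodology}
This paper, including its proofs, was written by an AI model. It has not been refereed.

\begin{thebibliography}{99}

\bibitem{AI16} D.~Achlioptas and F.~Iliopoulos. Focused stochastic local search and the Lov\'asz local lemma. In \emph{Proc.\ SODA}, 2016. arXiv:1507.07633.

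\bibitem{CF69} P.~Cartier and D.~Foata. \emph{Probl\`emes combinatoires de commutation et r\'earrangements}. Lecture Notes in Mathematics 85, Springer, 1969.

\bibitem{GHJ26} M.~Gao, K.~He, and T.~Jiang. Tight variable-occurrence bounds and exponential separations for Moser--Tardos and WalkSAT on 3-CNF. arXiv:2611.09335, 2026.

\bibitem{GST16} H.~Gebauer, T.~Szab\'o, and G.~Tardos. The local lemma is asymptotically tight for SAT. \emph{J.~ACM}, 63(5), 2016. arXiv:1006.0744.

\bibitem{Har16} D.~G. Harris. Lopsidependency in the Moser--Tardos framework: beyond the lopsided Lov\'asz local lemma. \emph{ACM Trans.\ Algorithms}, 13(1), 2016. arXiv:1610.02420.

\bibitem{HM89} S.~Hart and A.~Mas-Colell. Potential, value, and consistency. \emph{Econometrica}, 57(3):589--614, 1989.

\bibitem{HLS23} K.~He, Q.~Li, and X.~Sun. Moser--Tardos algorithm: beyond Shearer's bound. In \emph{Proc.\ SODA}, 2023. arXiv:2111.06527.

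\bibitem{KS11} K.~Kolipaka and M.~Szegedy. Moser and Tardos meet Lov\'asz. In \emph{Proc.\ STOC}, 2011.

\bibitem{Kol18} V.~Kolmogorov. Commutativity in the algorithmic Lov\'asz local lemma. \emph{SIAM J.\ Comput.}, 47(6), 2018.

\bibitem{KST93} J.~Kratochv\'il, P.~Savick\'y, and Z.~Tuza. One more occurrence of variables makes satisfiability jump from trivial to NP-complete. \emph{SIAM J.\ Comput.}, 22(1):203--210, 1993.

\bibitem{MSS15} A.~W. Marcus, D.~A. Spielman, and N.~Srivastava. Interlacing families I: bipartite Ramanujan graphs of all degrees. \emph{Ann.\ of Math.}, 182(1):307--325, 2015.

\bibitem{Mos09} R.~A. Moser. A constructive proof of the Lov\'asz local lemma. In \emph{Proc.\ STOC}, 2009.

\bibitem{MT10} R.~A. Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J.~ACM}, 57(2), 2010. arXiv:0903.0544.

\bibitem{Pap91} C.~H. Papadimitriou. On selecting a satisfying truth assignment. In \emph{Proc.\ FOCS}, 1991.

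\bibitem{Peg14} W.~Pegden. An extension of the Moser--Tardos algorithmic local lemma. \emph{SIAM J.\ Discrete Math.}, 28(2):911--917, 2014.

\bibitem{She85} J.~B. Shearer. On a problem of Spencer. \emph{Combinatorica}, 5(3):241--245, 1985.

\bibitem{Tov84} C.~A. Tovey. A simplified NP-complete satisfiability problem. \emph{Discrete Appl.\ Math.}, 8(1):85--89, 1984.

\end{thebibliography}

\end{document}
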